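\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\thalf}{\tfrac{1}{2}}
\newcommand{\sums}{\mathop{{\sum}^{*}}}
\newcommand{\intt}{\int_{-\infty}^{\infty}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\ochi}{\overline{\chi}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[On character sums and the sixth moment]{On character sums and the sixth moment of a Dirichlet $L$-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\sum_{n\le x}\chi(n)\ll x^{1/2}q^{41/240+\epsilon}$ for every nonprincipal character $\chi$ of prime modulus $q$. This improves the exponents $3/16$ of Burgess and $11/64$ of Petrow and Young. The main step is a sixth moment estimate for $L(\frac12+it,\chi)$ which goes beyond the hybrid Weyl bound on average over $t$.
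\end{abstract}

\maketitle

\section{Introduction}

Let $\chi$ be a primitive Dirichlet character of modulus $q>1$. A basic problem in analytic number theory is to find the least $\kappa$ such that
\begin{align}
\label{problem} \sum_{n\le x}\chi(n)\ll x^{\frac12}q^{\kappa+\epsilon}
\end{align}
for all $x\ge 1$ and $\epsilon>0$. The trivial bound and the P\'olya--Vinogradov inequality together give $\kappa=\frac14$, and the Lindel\"of hypothesis predicts $\kappa=0$. By partial summation, \eqref{problem} implies $L(\frac12,\chi)\ll q^{\kappa+\epsilon}$, so this is a strong form of the subconvexity problem for Dirichlet $L$-functions.

We recall what is known. Burgess \cite{bur} proved that
\begin{align}
\label{burgess} \sum_{x<n\le x+y}\chi(n)\ll y^{1-\frac1\nu}q^{\frac{\nu+1}{4\nu^2}+\epsilon}
\end{align}
for $q$ prime, $y\ge1$ and any fixed integer $\nu\ge 1$. The case $\nu=2$ gives $\kappa=\frac3{16}$. For the $L$-function one can now do better. The hybrid Weyl bound
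\begin{align}
\label{weyl} L(\thalf+it,\chi)\ll \big(q(1+|t|)\big)^{\frac16+\epsilon}
\end{align}
is due to Conrey and Iwaniec \cite{coniwa} and Young \cite{you} for real characters, and to Petrow and Young \cite{petyou1,petyou2} in general. It gives \eqref{problem} with $\kappa=\frac16$ if the sum is smoothed. A sharp cutoff, however, involves values of $t$ as large as a power of $q$, and then the growth of \eqref{weyl} in $t$ causes a loss. Petrow and Young \cite[Theorem 1.6]{petyou2} obtained in this way
\begin{align}
\label{pysum} \sum_{n\le x}\chi(n)\ll q^\epsilon\min\big(x^{\frac12}q^{\frac{11}{64}},\ x^{\frac{8}{15}}q^{\frac{7}{45}}\big).
\end{align}
As far as we know, neither \eqref{weyl} for small $t$ nor the exponent $\frac{11}{64}$ has since been improved by a power for general characters of prime modulus.

In this paper we improve both parts of \eqref{pysum} for every prime modulus.

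\begin{theorem}\label{main}
Let $\epsilon>0$ and let $\chi$ be a nonprincipal Dirichlet character of prime modulus $q$. For all $x\ge 1$ we have
\begin{align*}
\sum_{n\le x}\chi(n)\ll_\epsilon q^\epsilon\min\big(x^{\frac12}q^{\frac{41}{240}},\ x^{\frac{10}{19}}q^{\frac{3}{19}}\big).
\end{align*}
\end{theorem}

\noindent Note that $\frac{11}{64}=\frac16+\frac1{192}$ and $\frac{41}{240}=\frac16+\frac1{240}$. Thus we fall short of the Weyl exponent $\kappa=\frac16$, which remains open for \eqref{problem}. Theorem \ref{main} is stronger than \eqref{pysum} whenever $x>q^{1/3}$, and for smaller $x$ both are trivial. For $q^{0.36}\le x\le q^{0.65}$ it is stronger than \eqref{burgess} for every $\nu$. We remark that a zero-free half-plane $\Re(s)>\theta$ (a theorem of this kind is invoked in \cite{oai}) gives the bound $x^\theta q^\epsilon$. This is superior for short sums, but at $x=q^{1/2}$ it is weaker than Theorem \ref{main} unless $\theta\le\frac{101}{120}$.

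Theorem \ref{main} is a quick consequence of the following moment estimate, in which there is no averaging over the character.

\begin{theorem}\label{sixth}
Let $\chi$ and $q$ be as in Theorem \ref{main}. For $1\le T\le q^{\frac12}$ and any $\epsilon>0$ we have
\begin{align*}
\int_{-T}^{T}|L(\thalf+it,\chi)|^6\,dt\ll_\epsilon q^{1+\epsilon}\,T^{\frac74}.
\end{align*}
\end{theorem}

\noindent The results of \cite{you,petyou1} give $q^{1+\epsilon}T^2$ for this integral. Theorem \ref{sixth} shows that $L(\frac12+it,\chi)\ll q^{\frac16+\epsilon}T^{\frac18}$ on average over $|t|\le T$, which is a sub-Weyl bound as soon as $T$ is a positive power of $q$.

The sixth moment is the contribution of the Eisenstein series to a cubic moment of $GL(2)$ $L$-functions. This was the point of departure in \cite{coniwa,you,petyou1}, and we follow those papers in using the Kuznetsov formula and Poisson summation in three variables. The cubic moment itself is expected to be as large as $qT^2$, on account of the cusp forms. To suppress them we use the amplification method of Friedlander and Iwaniec \cite{friiwa}. Cubic moments twisted by a Hecke eigenvalue have been studied before, for instance in \cite{pet,petyou3}. However, the known bounds leave no room to amplify a single Eisenstein series within a spectral window of length one. We amplify all of the Eisenstein series at once, by attaching to a form $f$ with spectral parameter $t_f$ an amplifier with coefficients $\ochi(p)p^{it_f}$. Factors $n^{it_f}$ of this kind also occur in the large sieve inequalities of Deshouillers and Iwaniec \cite{desiwa} and Luo \cite{luo}. When the square of our amplifier is expanded, the cross terms carry the factor $(p_1/p_2)^{it_f}$, and we show that its oscillation saves $T^{1/2}$ in the cubic moment.

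In what follows, $\epsilon$ denotes an arbitrarily small positive number, not necessarily the same in each place, on which implied constants may depend. We always assume that $q$ is large. A quantity is \emph{negligible} if it is $O(q^{-A})$, with $A$ fixed but as large as we wish. A smooth function is \emph{flat} if it is supported in a fixed compact subset of $(0,\infty)^d$ and its partial derivatives of order $j$ are $O_j(q^{\epsilon(j+1)})$ for all $j\ge0$.

\section{Preliminaries}

\subsection{Poisson summation and mean values}

Write $e(x)=e^{2\pi i x}$ and $e_c(x)=e(x/c)$. If $F$ is a function on $(\mathbb{Z}/c\mathbb{Z})^3$ and $g$ is a Schwartz function on $\mathbb{R}^3$, then
\begin{align}
\label{poisson} \sum_{\n\in\mathbb{Z}^3}F(\n)g(\n)=\frac1{c^3}\sum_{\m\in\mathbb{Z}^3}\Big(\sum_{\x\bmod c}F(\x)e_c(\m\cdot\x)\Big)\int_{\mathbb{R}^3}g(\x)e_c(-\m\cdot\x)\,d\x.
\end{align}
We will also use a standard mean value inequality.

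\begin{lemma}\label{mvt}
Let $U\ge1$ and fix $C>0$. For any finite collection of complex numbers $c_b$ and positive numbers $y_b$, we have
\[
\int_{-CU}^{CU}\Big|\sum_b c_b\,y_b^{iu}\Big|^2du\ll U\sum_{|\log(y_b/y_{b'})|\le 1/U}|c_b\,c_{b'}|.
\]
\end{lemma}

\proof
Choose a nonnegative Schwartz function $g$ such that $g\ge1$ on $[-C,C]$ and $\intt g(u)e^{iu\xi}du=0$ for $|\xi|>1$. Insert the weight $g(u/U)$, extend the integral to $\mathbb{R}$ and expand the square.
\endproof

\subsection{Automorphic forms and $L$-functions}

The facts in this subsection and the next two may be found in \cite{petyou1}, and in \cite{coniwa,you} when $\chi$ is real.

Let $f$ run over an orthonormal basis of Hecke--Maass cusp forms of weight $0$, level $q$ and nebentypus $\ochi^2$. Denote by $t_f$ the spectral parameter, by $\sigma_f=\pm1$ the parity and by $\lambda_f(n)$ the Hecke eigenvalues. Put $\mu_f(n)=\chi(n)\lambda_f(n)$ if $q\nmid n$, and $\mu_f(n)=0$ otherwise. These are the Hecke eigenvalues of a newform of level $q^2$ and trivial nebentypus. In particular they are real, and
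\begin{align}
\label{hecke} \mu_f(m)\mu_f(n)=\sum_{\substack{d\mid (m,n)\\ q\nmid d}}\mu_f\Big(\frac{mn}{d^2}\Big).
\end{align}
The $L$-function $\sum_n\mu_f(n)n^{-s}$ has root number $\sigma_f$. We write $L(f)$ for its value at $s=\frac12$. By a theorem of Guo \cite{guo}, we have
\begin{align}
\label{pos} L(f)\ge0.
\end{align}

We extend this notation to the Eisenstein series $f=E_t$, where $t\in\mathbb{R}$. For these, $t_f=t$, $\sigma_f=1$, and
\begin{align}
\label{eis} \mu_f(n)=\sum_{ab=n}\chi(a)\ochi(b)\Big(\frac ba\Big)^{it},\qquad L(f)=|L(\thalf+it,\chi)|^2.
\end{align}
Thus \eqref{hecke} and \eqref{pos} continue to hold. We abbreviate
\[
\int F(f)\,df=\sum_{f\ \text{cuspidal}}w_fF(f)+\intt w(t)F(E_t)\,dt,
\]
where $w_f$ and $w(t)$ are the nonnegative harmonic weights of the Kuznetsov formula, with the contributions of the two cusps combined in $w(t)$. For $1\le|t|\le q$ we have
\begin{align}
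\label{weight} w(t)\gg q^{-1}|L(1+2it,\chi^2)|^{-2}\gg q^{-1-\epsilon}.
\end{align}

We need three further results. The first is the cubic moment estimate of \cite{coniwa,you,petyou1}, which gives
\begin{align}
\label{cubic} \int_{|t_f|\le Y}L(f)^3\,df\ll q^\epsilon Y^{2+\epsilon}
\end{align}
for $Y\ge1$. The second is the Ramanujan bound on average \cite[Proposition 19.6]{dfi},
\begin{align}
\label{rs} \sum_{n\le Y}\mu_f(n)^2\ll Y^{1+\epsilon}\big(q(1+|t_f|)\big)^\epsilon,
\end{align}
which for Eisenstein series is clear from \eqref{eis}. The third is the bound
\begin{align}
\label{gbound} g(\chi,\psi):=\sum_{u,z\bmod q}\chi(u)\ochi(u+1)\ochi(z)\chi(z+1)\psi(uz-1)\ll q
\end{align}
for all nonprincipal characters $\psi$ modulo $q$. This was deduced from Deligne's work in \cite{coniwa} for real $\chi$ and in \cite{petyou1} in general.

\subsection{Approximate functional equation}

Let $\delta\in\{0,1\}$ be such that $\chi(-1)=(-1)^\delta$, let $\Gamma_{\mathbb{R}}(s)=\pi^{-s/2}\Gamma(s/2)$, and define
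\begin{align}
\label{vdef} \gamma_s(t)=\prod_{\pm}\frac{\Gamma_{\mathbb{R}}(\frac12+\delta+s\pm it)}{\Gamma_{\mathbb{R}}(\frac12+\delta\pm it)},\qquad V(y,t)=\frac1{2\pi i}\int_{(\epsilon)}y^{-s}\gamma_s(t)e^{s^2}\frac{ds}{s}.
\end{align}
When $\sigma_f=1$ we apply \cite[Theorem 5.3]{iwakow}, and when $\sigma_f=-1$ we have $L(f)=0$. So in every case
\begin{align}
\label{afe} L(f)^3=4(1+\sigma_f)\Big(\sum_{n\ge1}\frac{\mu_f(n)}{\sqrt n}V\Big(\frac nq,t_f\Big)\Big)^3.
\end{align}
The function $V(y,t)$ decays rapidly once $y>1+|t|$. For $\Re(s)=\epsilon$, the function $\gamma_s(t)$ is even in $t$, and it is holomorphic and of polynomial growth in $s$ and $t$ for $|\Im(t)|\le\frac12+\frac\epsilon2$. By Stirling's formula, for real $t\ge 2|s|+1$ we have
\begin{align}
\label{stirling} \gamma_s^{(j)}(t)\ll_j t^{\epsilon-j}(1+|s|)^{j}.
\end{align}

\subsection{Kuznetsov trace formula}

For $q\mid c$, define
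\[
S^\pm(m,n;c)=\chi(m)\ochi(n)\sums_{y\bmod c}\chi^2(y)\,e_c(my\pm n\overline y),
\]
where the star restricts the sum to $(y,c)=1$ and $\overline y$ is the inverse of $y$. Weil's bound, in the form given in \cite[Section 9]{knili}, implies that
\begin{align}
\label{weil} S^\pm(m,n;c)\ll (m,n,c)^{\frac12}q^{\frac12}c^{\frac12+\epsilon}.
\end{align}
Let $h$ be even, holomorphic and rapidly decaying in a strip slightly wider than $|\Im(t)|\le\frac12$. For positive integers $m,n$, the Kuznetsov formula states that
\begin{align}
\label{kuz+} \int h(t_f)\mu_f(m)\mu_f(n)\,df&=\mathbf{1}_{m=n}\mathbf{1}_{q\nmid m}H_0+\sum_{q\mid c}\frac{S^+(m,n;c)}{c}H^+\Big(\frac{4\pi\sqrt{mn}}{c}\Big),\\
\label{kuz-} \int \sigma_f h(t_f)\mu_f(m)\mu_f(n)\,df&=\sum_{q\mid c}\frac{S^-(m,n;c)}{c}H^-\Big(\frac{4\pi\sqrt{mn}}{c}\Big).
\end{align}
Here $H_0$, $H^+(x)$ and $H^-(x)$ are absolute constant multiples of
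\begin{align}
\label{bessel} \intt h(t)\,t\tanh(\pi t)\,dt,\qquad \intt \frac{J_{2it}(x)h(t)\,t}{\cosh(\pi t)}\,dt,\qquad \intt \frac{I_{2it}(x)h(t)\,t}{\cosh(\pi t)}\,dt
\end{align}
respectively. We treat the two signs together by setting
\[
\phi(u)=\cosh u\ \text{ in the $+$ case},\qquad \phi(u)=\sinh u\ \text{ in the $-$ case}.
\]
By the Mehler--Sonine integrals for the Bessel functions (see \cite{you}), there are absolute constants $c_\pm$ such that
\begin{align}
\label{mehler} H^\pm(x)=c_\pm\intt\cos\big(x\phi(u)\big)\intt h(t)\,t\tanh(\pi t)e^{2itu}\,dt\,du.
\end{align}

\subsection{Amplification}

Fix a small $\eta>0$. From now on $\epsilon$ is small in terms of $\eta$, and implied constants may depend on $\eta$. By \eqref{weyl}, the range $|t|\le q^\eta$ contributes $O(q^{1+2\eta+\epsilon})$ to the integral in Theorem \ref{sixth}, which is acceptable since $\eta$ is arbitrary. Negative values of $t$ are handled by replacing $\chi$ with $\ochi$. After dividing the remaining range into $O(\log^2q)$ intervals, it is therefore enough to prove that
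\begin{align}
\label{toprove} \int_T^{T+\Delta}|L(\thalf+it,\chi)|^6dt\ll q^{1+\epsilon}T^{\frac74},\qquad\text{where}\quad q^\eta\le T\le q^{\frac12},\quad \Delta=\frac{T}{\log q}.
\end{align}
Let
\[
\omega(t)=\exp\Big(-\frac{(t-T)^2}{\Delta^2}\Big),\qquad h_v(t)=\omega(t)e^{-2itv}+\omega(-t)e^{2itv}.
\]
In any fixed horizontal strip, $\omega(t)$ is negligible and rapidly decaying for $|t-T|\ge T/10$. Our main estimate concerns the twisted cubic moment
\[
\mathcal{M}(\ell,v)=\int h_v(t_f)\mu_f(\ell)L(f)^3\,df.
\]

\begin{proposition}\label{twisted}
Let $q^\eta\le T\le q^{\frac12}$. For any integer $1\le \ell\le 4T^{\frac12}$ and any real $v$ with $T^{-\frac12}\le |v|\le1$, we have
\[
\mathcal{M}(\ell,v)\ll q^\epsilon\ell^{\frac12}T^{\frac32}.
\]
\end{proposition}

Let us show that this implies \eqref{toprove}. Let $P=T^{1/4}$, let $\mathcal{P}$ be the set of primes in $(P,2P]$, and define
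\[
A(f,t)=\sum_{p\in\mathcal{P}}\ochi(p)p^{it}\mu_f(p),\qquad
\mathcal{A}=\int_{t_f\in\mathbb{R}}\sum_\pm \omega(\pm t_f)\,|A(f,\pm t_f)|^2L(f)^3\,df.
\]
We expand the square as a sum over $p_1,p_2\in\mathcal{P}$. By \eqref{pos}, \eqref{rs} and \eqref{cubic}, the terms with $p_1=p_2$ contribute $O(q^\epsilon PT^2)$ in total. A term with $p_1\ne p_2$ contributes
\[
\ochi(p_1)\chi(p_2)\,\mathcal{M}(p_1p_2,v),\qquad v=\thalf\log(p_2/p_1),
\]
up to a negligible error from the forms with $t_f\notin\mathbb{R}$. Since $\frac1{4P}\le|v|\le1$, Proposition \ref{twisted} applies and gives
\begin{align}
\label{aupper} \mathcal{A}\ll q^\epsilon\big(PT^2+P^3T^{\frac32}\big).
\end{align}

On the other hand, \eqref{eis} shows that
\[
A(E_t,t)=|\mathcal{P}|+\sum_{p\in\mathcal{P}}\ochi^2(p)p^{2it}.
\]
Let $\mathcal{E}$ be the set of $t\in[T,T+\Delta]$ for which the last sum exceeds $|\mathcal{P}|/2$ in absolute value. By Lemma \ref{mvt}, this set has measure $O(T/|\mathcal{P}|)$. So by \eqref{weyl}, it contributes $O(q^{1+\epsilon}T^2/P)$ to \eqref{toprove}. Outside $\mathcal{E}$ we have $|A(E_t,t)|\ge|\mathcal{P}|/2$. As all terms of $\mathcal{A}$ are nonnegative, \eqref{weight} and \eqref{aupper} give
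\[
\int_T^{T+\Delta}|L(\thalf+it,\chi)|^6dt\ll q^{1+\epsilon}\Big(\frac{T^2}{P}+\frac{\mathcal{A}}{P^2}\Big)\ll q^{1+\epsilon}\Big(\frac{T^2}{P}+PT^{\frac32}\Big),
\]
which is \eqref{toprove}.

\subsection{Completing the set-up}

It remains to prove Proposition \ref{twisted}. We insert \eqref{afe} into $\mathcal{M}(\ell,v)$ and apply a smooth dyadic partition of unity to each of the three sums. The pieces with $n>q^{1+\epsilon}T$ are negligible. In the others we open $V$ using \eqref{vdef}, and truncate the three integrals to $|s_i|\le q^\epsilon$ at a negligible cost. It then suffices to prove the bound of Proposition \ref{twisted} for
\[
\int(1+\sigma_f)h(t_f)\mu_f(\ell)\prod_{i=1}^3\Big(\frac{1}{\sqrt{N_i}}\sum_{n_i\ge1}\mu_f(n_i)V_i\Big(\frac{n_i}{N_i}\Big)\Big)df,
\]
where the $V_i$ are flat, $N_i\le q^{1+\epsilon}T$, and
\begin{align}
\label{hdef} h(t)=h_v(t)\gamma(t),\qquad \gamma(t)=\gamma_{s_1}(t)\gamma_{s_2}(t)\gamma_{s_3}(t).
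\end{align}

Next we apply \eqref{hecke} to $\mu_f(n_1)\mu_f(n_2)$ and to $\mu_f(\ell)\mu_f(n_3)$. This introduces a sum over $d\ll N_1$ and $d'\mid\ell$ with weight $d^{-1}d'^{-1/2}$, in which $(N_1,N_2,N_3,\ell)$ is replaced by $(N_1/d,N_2/d,N_3/d',\ell/d')$. The weights sum to $O(q^\epsilon)$. So after renaming the parameters and writing $N=N_1N_2N_3$, we need to show that
\begin{align}
\label{toprove2} \frac1{\sqrt N}\sum_{\n}\prod_{i=1}^3V_i\Big(\frac{n_i}{N_i}\Big)\int(1+\sigma_f)h(t_f)\mu_f(n_1n_2)\mu_f(\ell n_3)\,df\ll q^\epsilon\ell^{\frac12}T^{\frac32}.
\end{align}
For this we use \eqref{kuz+} and \eqref{kuz-}, together with the following description of the transforms.

\begin{lemma}\label{transform}
Let $h$ be as in \eqref{hdef}, and let $X=2T/|\phi'(v)|$. Then $H_0$ is negligible. Moreover there are flat functions $W_1$ and $W_2$ such that for all $x>0$ and any fixed $A$,
\[
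H^\pm(x)=Te^{ix\phi(v)}W_1\Big(\frac xX\Big)+Te^{-ix\phi(v)}W_2\Big(\frac xX\Big)+O\big(q^{-A}\min(1,x^{\frac23})\big).
\]
\end{lemma}

\proof
The two terms of $h_v$ contribute equally to $H_0$ and to \eqref{mehler}, as we see by changing the signs of $t$ and $u$. Let $k(t)$ be the product of $\omega(t)\gamma(t)\,t\tanh(\pi t)$ with a smooth cutoff in $t/T$, equal to $1$ for $|t-T|\le T/10$ and to $0$ for $|t-T|\ge T/5$. The part removed by the cutoff and its second derivative have negligible $L^1$-norms, so this part has a negligible effect, uniformly in $x$. By \eqref{stirling} we have $k^{(j)}(t)\ll q^{\epsilon(j+1)}T^{1-j}$, and hence
\begin{align}
\label{khat} \intt k(t)e^{2it(u-v)}dt\ll_j q^\epsilon T^2\big(1+q^{-\epsilon}T|u-v|\big)^{-j}.
\end{align}
Taking $u=0$ and noting that $T|v|\ge q^{\eta/2}$, we see that $H_0$ is negligible.

Put $\rho=q^{2\epsilon}/T$, with $\epsilon$ as in \eqref{khat}. Up to a negligible error, $H^\pm(x)$ is the sum over $\iota\in\{1,-1\}$ of
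\begin{align}
\label{double} c_\pm\intt\intt k(t)\,b\Big(\frac{u-v}{\rho}\Big)e^{i\iota x\phi(u)+2it(u-v)}\,du\,dt,
\end{align}
where $b$ is a fixed bump function equal to $1$ on $[-1,1]$. Since $|\phi'(v)|\ge|v|\ge T^{-1/2}$, we have $\phi'(u)=(1+o(1))\phi'(v)$ on the support of the integrand.

Suppose that $x\notin[X/2,2X]$. Then the $u$-derivative of the phase is $\gg B:=T+x|\phi'(v)|$ in absolute value, and for $j\ge2$ its $j$-th derivative is $\ll x\ll B\rho^{1-j}$. Each integration by parts in $u$ therefore saves a factor $B\rho\ge q^{2\epsilon}$, and \eqref{double} is negligible. So we may multiply \eqref{double} by a fixed bump function of $x/X$ which is supported in $[\frac13,3]$. For such $x$ we have $x(\phi(u)-\phi(v))\ll q^{2\epsilon}$. Together with \eqref{khat}, this shows that the result is $Te^{i\iota x\phi(v)}$ times a flat function of $x/X$.

This proves the formula with a negligible error term. For $x\le1$ the main terms vanish, and moving the contours in \eqref{bessel} to $\Im(t)=-\frac38$ gives $H^\pm(x)\ll q^{O(1)}x^{3/4}$. A weighted geometric mean of the two bounds gives the stated error term.
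\endproof

By \eqref{weil}, the error term in Lemma \ref{transform} makes a negligible contribution to \eqref{toprove2}. Writing $c=qr$, we have thus reduced Proposition \ref{twisted} to proving, for each sign, that
\begin{align}
\label{goal} \mathcal{S}\ll q^\epsilon(\ell T)^{\frac12},
\end{align}
where
\begin{align*}
\mathcal{S}=\frac1{\sqrt N}\sum_{r\ge1}\sum_{\n}\frac{S^\pm(n_1n_2,\ell n_3;qr)}{qr}\,e\Big(\frac{2\alpha\sqrt{\ell n_1n_2n_3}}{qr}\Big)W\Big(\frac{n_1}{N_1},\frac{n_2}{N_2},\frac{n_3}{N_3},\frac rR\Big).
\end{align*}
Here $W$ is flat, $\alpha$ is one of the numbers $\phi(v)$ and $-\phi(v)$, and
\[
R=\frac{\sqrt{\ell N}}{qX}.
\]
Since $X\gg T$, we have $R\ll q^\epsilon(\ell qT)^{1/2}\ll q^{7/8+\epsilon}$. In particular $q\nmid r$.

\section{Proof of Theorem \ref{sixth}}

In this section we prove \eqref{goal}. We will use the parameters
\begin{align*}
Z=|\alpha|X,\qquad U=\phi'(v)^2Z,\qquad M_i=\frac{qRZ}{N_i},\qquad D=M_1M_2M_3R.
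\end{align*}
For both signs we have $Z\ge2T|\tanh v|$ and $U=T|\sinh 2v|$, so that
\begin{align}
\label{zu} Z\gg T^{\frac12},\qquad T^{\frac12}\ll U\ll T.
\end{align}
From the definition of $R$ and the bound $N_i\le q^{1+\epsilon}T$, we get
\begin{align}
\label{lengths} M_1M_2=\alpha^2\ell N_3\ll q^{1+\epsilon}\ell T,\qquad M_3R=\frac{|\alpha|\ell N_1N_2}{qX}\ll q^{1+\epsilon}\ell U.
\end{align}

\subsection{Poisson summation}

Applying \eqref{poisson} with modulus $qr$ gives
\begin{align}
\label{afterpoisson} \mathcal{S}=\frac1{\sqrt N}\sum_{r\ge1}\frac1{(qr)^4}\sum_{\m\in\mathbb{Z}^3}G(\m,r)I(\m,r),
\end{align}
where
\begin{align*}
G(\m,r)&=\sum_{\x\bmod qr}S^\pm(x_1x_2,\ell x_3;qr)\,e_{qr}(\m\cdot\x),\\
I(\m,r)&=\int_{(0,\infty)^3}e\Big(\frac{2\alpha\sqrt{\ell x_1x_2x_3}-\m\cdot\x}{qr}\Big)W\Big(\frac{x_1}{N_1},\frac{x_2}{N_2},\frac{x_3}{N_3},\frac rR\Big)d\x.
\end{align*}

\begin{lemma}\label{statp}
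Let $Y=m_1m_2m_3/(\alpha^2\ell qr)$. With a negligible error in \eqref{afterpoisson}, we may assume that each $m_i$ has the same sign as $\alpha$, and replace $I(\m,r)$ by
\[
\frac{N}{Z^{3/2}}\,e(-Y)\,W^*\Big(\frac{|m_1|}{M_1},\frac{|m_2|}{M_2},\frac{|m_3|}{M_3},\frac rR\Big)
\]
for some flat function $W^*$.
\end{lemma}

\proof
The derivative of the phase with respect to $x_i/N_i$ is the difference of two terms. The first has size $\asymp Z$ and the sign of $\alpha$. The second has size $\asymp Z|m_i|/M_i$ and the sign of $m_i$. Call the index $i$ exceptional unless $m_i$ has the sign of $\alpha$ and $|m_i|\asymp M_i$, with suitable absolute constants. If there are exceptional indices, we choose one for which $|m_i|/M_i$ is largest and integrate by parts repeatedly in $x_i$. Each step saves a factor $q^{-\epsilon}Z(1+\max_j|m_j|/M_j)$. By \eqref{zu}, the total contribution of these $\m$ is negligible.

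For the other $\m$ we have $|Y|\asymp Z$, and the numbers $x_i^0=qrY/m_i$ are positive and of size $\asymp N_i$. They satisfy $\alpha(\ell x_1^0x_2^0x_3^0)^{1/2}=qrY$. The substitution $x_i=x_i^0\xi_i$ thus gives
\[
I(\m,r)=x_1^0x_2^0x_3^0\int_{(0,\infty)^3}e\big(Y\Psi(\xi)\big)W\Big(\frac{x_1^0\xi_1}{N_1},\frac{x_2^0\xi_2}{N_2},\frac{x_3^0\xi_3}{N_3},\frac rR\Big)d\xi,
\]
where $\Psi(\xi)=2\sqrt{\xi_1\xi_2\xi_3}-\xi_1-\xi_2-\xi_3$. The only critical point of $\Psi$ is $(1,1,1)$. There $\Psi=-1$, and the Hessian has eigenvalues $\frac12,-1,-1$. The stationary phase expansion \cite[Theorem 7.7.5]{hor} expresses the integral as a sum over $j<j_0$ of terms $e(-Y)|Y|^{-3/2-j}$, multiplied by linear combinations of derivatives of the amplitude at $(1,1,1)$ of order at most $2j$. These derivatives are flat functions of $|m_i|/M_i$ and $r/R$. By \eqref{zu}, the remainder is negligible when $j_0$ is large enough.
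\endproof

\subsection{Reciprocity}

We now evaluate the complete sum. Write $\ell'=\pm\ell$, with the same sign as in $S^\pm$, and define
\[
J(\m,r)=\frac1q\sum_{u,z\bmod q}\chi(u)\ochi(u+m_1)\ochi(z)\chi(z+m_3)\,e_q\big(\overline{\ell' r}\,m_2uz\big).
\]
We do not assume that $r$ and $\ell$ are coprime.

\begin{lemma}\label{arith}
Suppose that $q\nmid r$. There is a set $\Omega(m_3,r)$ of residue classes $k\bmod q\ell$, independent of $m_1$ and $m_2$, such that
\begin{align}
\label{kcong} kr+m_3\equiv0\bmod q\ell
\end{align}
for every $k\in\Omega(m_3,r)$, and
\[
G(\m,r)=\chi(\mp1)(qr)^2J(\m,r)\,e\Big(\frac{m_1m_2m_3}{\ell' qr}\Big)\sum_{k\in\Omega(m_3,r)}e\Big(\frac{m_1m_2k}{\ell' q}\Big).
\]
\end{lemma}

\proof
Let $\Theta=x_1x_2y+\ell'x_3\overline y+\m\cdot\x$. By the Chinese remainder theorem we have $G(\m,r)=G_qG_r$, where
\[
G_q=\sums_{y\bmod q}\ \sum_{\x\bmod q}\chi(x_1x_2y^2)\ochi(\ell x_3)e_q(\overline r\Theta),\qquad
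G_r=\sums_{y\bmod r}\ \sum_{\x\bmod r}e_r(\overline q\Theta).
\]
In $G_q$, the sums over $x_1$ and $x_3$ are Gauss sums. Since $\tau(\chi)\tau(\ochi)=\chi(-1)q$, we get
\[
G_q=\chi(-1)\ochi(\ell)\,q\sums_{y\bmod q}\ \sum_{x_2\bmod q}\chi(x_2y^2)\ochi(x_2y+m_1)\chi(\ell'\overline y+m_3)e_q(\overline rm_2x_2).
\]
The substitution $u=x_2y$, $z=\ell'\overline y$ turns this into $\chi(\mp1)q^2J(\m,r)$.

In $G_r$, the sums over $x_1$ and $x_3$ force $x_2\equiv-m_1\overline y$ and $\ell'\overline y\equiv-m_3\bmod r$. Putting $z\equiv-\overline{qy}$, we obtain
\[
G_r=r^2\sums_{\substack{z\bmod r\\ \ell'qz\equiv m_3\bmod r}}e\Big(\frac{m_1m_2z}{r}\Big).
\]
For each such $z$, define the integer $k$ by $\ell'qz=m_3+kr$. This gives an injective map from the classes $z\bmod r$ to the classes $k\bmod q\ell$, and we let $\Omega(m_3,r)$ be its image. The lemma now follows from the identity
\[
\frac zr=\frac{m_3}{\ell'qr}+\frac{k}{\ell'q}.
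\]
\endproof

The exponentials from Lemmas \ref{statp} and \ref{arith} combine neatly. Since $\cosh^2v-\sinh^2v=1$, we have
\[
\frac{m_1m_2m_3}{\ell'qr}-Y=(\pm\alpha^2-1)Y=\pm\phi'(v)^2Y=U'\cdot\frac{m_1m_2}{M_1M_2}\cdot\frac{|m_3|R}{M_3r},
\]
where $U'\in\{U,-U\}$ does not depend on $\m$ or $r$. Also $N^{1/2}(qR)^{-2}Z^{-3/2}=(qD)^{-1/2}$. We absorb $(R/r)^2$ into $W^*$, and separate its four variables by Mellin inversion at the cost of a factor $q^\epsilon$. Hence \eqref{goal} will follow if we prove that
\begin{align}
\label{goal2} \mathcal{T}\ll q^\epsilon(q\ell TD)^{\frac12},
\end{align}
where
\begin{align*}
\mathcal{T}=\sum_{\m,r}\ \sum_{k\in\Omega(m_3,r)}c_1(m_1,m_2)c_2(m_3,r)J(\m,r)\,e\Big(\frac{m_1m_2k}{\ell'q}\Big)e\Big(U'\frac{m_1m_2}{M_1M_2}\frac{|m_3|R}{M_3r}\Big).
\end{align*}
The sum is over $r\asymp R$ and over integers $m_i$ of the same sign as $\alpha$ with $|m_i|\asymp M_i$, and $c_1,c_2$ are arbitrary coefficients bounded by $1$. Note that $|\Omega(m_3,r)|\le(r,\ell)$, by \eqref{kcong} and because $q\nmid r$.

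\subsection{Estimation of the dual sum}

\subsubsection{The case $q\mid m_1m_2m_3$}

The sum $\sum_{u\bmod q}\chi(u)\ochi(u+m)$ equals $q-1$ if $q\mid m$, and $-1$ otherwise. If $q\mid m_2$, then $qJ(\m,r)$ is the product of two such sums, with $m=m_1$ and $m=m_3$. If $q\nmid m_2$ and $q\mid m_1$, then for $z\not\equiv0$ the sum over $u$ in $J(\m,r)$ equals $-1$, and one such sum remains, with $m=m_3$. The case $q\nmid m_2$, $q\mid m_3$ is symmetric. Thus
\[
|J(\m,r)|\le q^{j-2}
\]
when exactly $j\ge1$ of the $m_i$ are divisible by $q$. As the $m_i$ are nonzero, there are $O(Dq^{-j})$ such pairs $(\m,r)$. By \eqref{zu} and \eqref{lengths}, their contribution to $\mathcal{T}$ is
\[
\ll \ell Dq^{-2}\ll q^{-1+\epsilon}\ell^2TD^{\frac12}\ll q^\epsilon D^{\frac12},
\]
which is more than enough for \eqref{goal2}.

\subsubsection{The case $q\nmid m_1m_2m_3$}

Call the contribution of these terms $\mathcal{T}'$. Put $a=m_1m_2$. By \eqref{kcong} we have $q\nmid k$ and $m_3\overline r\equiv-k\bmod q$. Replacing $(u,z)$ by $(m_1u,m_3z)$ in $J(\m,r)$, we find that
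\[
J(\m,r)\,e\Big(\frac{ak}{\ell'q}\Big)=K(-\overline{\ell'}ak)\,e\Big(\frac{\overline qak}{\ell'}\Big)=:\Phi(a,k),
\]
where $\overline{\ell'}$ is taken modulo $q$, $\overline q$ is taken modulo $\ell$, and
\[
K(n)=\frac1q\sum_{u,z\bmod q}\chi(u)\ochi(u+1)\ochi(z)\chi(z+1)\,e_q\big(n(uz-1)\big).
\]

\begin{lemma}\label{norm}
The matrix $(\Phi(a,k))$, with rows and columns indexed by the residue classes modulo $q\ell$ that are prime to $q$, has operator norm $O((q\ell)^{1/2})$.
\end{lemma}

\proof
The matrix is the tensor product of a matrix modulo $\ell$ and a matrix modulo $q$. The first is a discrete Fourier matrix, and has norm $\ell^{1/2}$. After a permutation of its columns, the second is convolution by $K$ on $(\mathbb{Z}/q\mathbb{Z})^\times$. Its norm is therefore the largest absolute value of
\[
\sums_{n\bmod q}K(n)\overline\psi(n)
\]
as $\psi$ runs over the characters modulo $q$. For nonprincipal $\psi$ this sum equals $\tau(\overline\psi)g(\chi,\psi)/q$, which is $O(q^{1/2})$ by \eqref{gbound}. For principal $\psi$ it equals
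\[
\sum_{uz\equiv1\bmod q}\chi(u)\ochi(u+1)\ochi(z)\chi(z+1)-\frac1q=\sum_{u\not\equiv-1\bmod q}\chi(u)-\frac1q\ll1.
\]
\endproof

To separate the variables in the last exponential of $\mathcal{T}$, fix a smooth function $w_0$ with compact support in $(0,\infty)$ which equals $1$ at all the values taken by $\frac{m_1m_2}{M_1M_2}\frac{|m_3|R}{M_3r}$. We have
\[
w_0(y)e(U'y)=\frac1{2\pi}\intt\widetilde w(u)y^{iu}du,\qquad \widetilde w(u)=\int_0^\infty w_0(y)e(U'y)y^{-iu}\frac{dy}{y}.
\]
For $|u|\asymp U$, the second derivative test gives $\widetilde w(u)\ll U^{-1/2}$. Outside this range, integration by parts gives $\widetilde w(u)\ll_j(U+|u|)^{-j}$ for all $j$, so by \eqref{zu} those $u$ contribute negligibly. Hence for some constant $C$ we have, up to a negligible error,
\[
\mathcal{T}'\ll U^{-\frac12}\int_{-CU}^{CU}\Big|\sum_{\substack{a,k\bmod q\ell\\ q\nmid ak}}\Phi(a,k)F_1(a,u)F_2(k,u)\Big|du,
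\]
where
\begin{align*}
F_1(a,u)&=\sum_{m_1m_2\equiv a\bmod q\ell}c_1(m_1,m_2)(m_1m_2)^{iu},\\
F_2(k,u)&=\sum_{\substack{m_3,r\\ k\in\Omega(m_3,r)}}c_2(m_3,r)\Big(\frac{|m_3|}{r}\Big)^{iu}.
\end{align*}
By Lemma \ref{norm}, the Cauchy--Schwarz inequality and Lemma \ref{mvt}, it follows that
\begin{align}
\label{bilinear} \mathcal{T}'\ll (q\ell U\,\mathcal{N}_1\mathcal{N}_2)^{\frac12},
\end{align}
where $\mathcal{N}_1$ and $\mathcal{N}_2$ are the counts which we now describe and estimate.

The quantity $\mathcal{N}_1$ is the number of $(m_1,m_2,m_1',m_2')$ with
\[
m_1m_2\equiv m_1'm_2'\bmod q\ell,\qquad m_1m_2-m_1'm_2'\ll \frac{M_1M_2}{U}.
\]
By the divisor bound, \eqref{lengths} and \eqref{zu}, we have
\[
\mathcal{N}_1\ll q^\epsilon M_1M_2\Big(1+\frac{M_1M_2}{q\ell U}\Big)\ll q^\epsilon M_1M_2\frac TU.
\]

The quantity $\mathcal{N}_2$ is the number of $(m_3,r,m_3',r',k)$ with
\[
k\in\Omega(m_3,r)\cap\Omega(m_3',r'),\qquad m_3r'-m_3'r\ll\frac{M_3R}{U}.
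\]
By \eqref{kcong}, the difference $m_3r'-m_3'r$ is divisible by $q\ell$. By \eqref{lengths}, it can therefore take only $O(q^\epsilon)$ values. Once this value, $m_3$ and $r'$ are chosen, the nonzero product $m_3'r$ is determined. That leaves $O(q^\epsilon)$ choices for $(m_3',r)$, and then at most $(r',\ell)$ choices for $k$. Thus
\[
\mathcal{N}_2\ll q^\epsilon M_3\sum_{r'\asymp R}(r',\ell)\ll q^\epsilon M_3R.
\]

Inserting these two estimates into \eqref{bilinear} gives $\mathcal{T}'\ll q^\epsilon(q\ell TD)^{1/2}$. This establishes \eqref{goal2}, and with it Proposition \ref{twisted} and Theorem \ref{sixth}.

\section{Proof of Theorem \ref{main}}

Write $S(x)=\sum_{n\le x}\chi(n)$. By periodicity we may assume that $x\le q$. For a parameter $1\le T\le q^{1/3}$, consider the average
\[
\widetilde S=\frac Tx\int_x^{x+x/T}S(y)\,dy=\frac1{2\pi i}\int_{(2)}L(s,\chi)\,x^s\,\frac{T\big((1+T^{-1})^{s+1}-1\big)}{s(s+1)}\,ds.
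\]
We move the contour to $\Re(s)=\frac12$, where the last factor is $O(\min(|s|^{-1},T|s|^{-2}))$. By \eqref{weyl}, the range $|\Im(s)|>q^{1/2}$ contributes
\[
\ll x^{\frac12}q^{\frac16+\epsilon}\,Tq^{-\frac5{12}}\ll x^{\frac12}q^{\frac16}.
\]
For $1\le Y\le q^{1/2}$, Theorem \ref{sixth} and H\"older's inequality give
\[
\int_{-Y}^Y|L(\thalf+it,\chi)|\,dt\ll q^{\frac16+\epsilon}Y^{\frac98}.
\]
Summing over dyadic ranges, we conclude that $\widetilde S\ll x^{1/2}q^{1/6+\epsilon}T^{1/8}$. The difference $\widetilde S-S(x)$ is an average of character sums over intervals of length at most $x/T$. So by \eqref{burgess},
\begin{align}
\label{final} S(x)\ll q^\epsilon\Big(x^{\frac12}q^{\frac16}T^{\frac18}+\Big(\frac xT\Big)^{1-\frac1\nu}q^{\frac{\nu+1}{4\nu^2}}\Big).
\end{align}

With $\nu=2$ and $T=q^{1/30}$, both terms inside the bracket equal $x^{1/2}q^{41/240}$. This is the first bound of the theorem. The second bound is trivial for $x<q^{1/3}$. For $q^{1/3}\le x\le q$ we take $\nu=3$ and $T=(x^3/q)^{4/57}$, which lies in $[1,q^{1/3}]$. Both terms inside the bracket in \eqref{final} then equal $x^{10/19}q^{3/19}$, and the proof is complete.

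\end{document}
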